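\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\IA}{{\mathbb A}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IF}{{\mathbb F}}
\newcommand{\IG}{{\mathbb G}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IT}{{\mathbb T}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\D}{\Delta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Var}{Var}

\title{K-polystability of polarized Fano fibrations in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the smooth non-compact polarized Fano fibrations of dimension three and decide the K-polystability of every one of them. There are $59$ families. All members are K-polystable except two threefolds, both toric degenerations of the quintic del Pezzo surface. As an application, every complete non-compact shrinking K\"ahler-Ricci soliton of complex dimension three lies in one of $57$ explicit families.
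\end{abstract}

\maketitle

\section{Introduction}

Complete gradient shrinking K\"ahler-Ricci solitons, or \emph{shrinkers}, model finite time singularities of the K\"ahler-Ricci flow. In complex dimension two there are four non-compact shrinkers, all of them toric \cite{CDS24,CCD,BCCD24,LW23}. In any dimension, Sun and Zhang \cite[Theorem 3.1]{SZ24} showed that a shrinker is a \emph{polarized Fano fibration}. That is, it has a projective morphism $\pi:X\to Y$ with connected fibers to an affine cone, $-K_X$ is $\pi$-ample, and the soliton field lifts a Reeb field of $Y$. They conjectured that a polarized Fano fibration carries a shrinker if and only if it is K-polystable. The necessity of K-polystability was proved by Esparza and Zhang \cite{EZ26}, after the asymptotically conical case \cite{CE25}.

The classification of shrinkers in dimension three therefore requires a list of the underlying varieties and a decision on the stability of each. For compact $X$ this is the Iskovskikh-Mori-Mukai classification together with the Calabi problem, see \cite{ACC+,MW23}. We solve both problems for non-compact $X$.

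\begin{thm}\label{main}
The smooth threefolds that admit a polarized Fano fibration $X\to Y$ with $\dim Y>0$ form $59$ families. There are $46$, $5$ and $8$ families with $\dim Y=1$, $2$ and $3$ respectively.

Every such threefold has a K-polystable polarization, with exactly two exceptions. These are the quintic del Pezzo fibrations over $\IA^1$ whose central fibers have singularities $2A_1$ and $A_2+A_1$. They are K-unstable for every polarization.
\end{thm}

The thirteen cases with $\dim Y\ge2$ follow quickly from Mori theory (Proposition \ref{higher}), and we include them to make the list complete. The substance of the paper is the case $Y=\IA^1$.

\begin{thm}[Propositions \ref{large}, \ref{small}, \ref{nonnormal} and \ref{reducible}]\label{list}
Let $X\to\IA^1$ be as above, with central fiber $S_0$ of degree $d$. Then $X$ is one of the following, and all of these exist.
\begin{enumerate}
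\item A product of a smooth del Pezzo surface and $\IA^1$ (ten families).
\item One of $23$ threefolds for which $S_0$ has Du Val singularities:
\[
\begin{array}{c|l||c|l}
d&\text{singularities}&d&\text{singularities}\\\hline
8&A_1&4&A_3,\ A_4,\ D_4,\ D_5\\
7&A_1&3&D_4,\ D_5,\ E_6\\
6&A_1\text{ (twice)},\ 2A_1,\ A_2,\ A_2+A_1&2&E_6,\ E_7\\
5&A_1,\ 2A_1,\ A_2,\ A_2+A_1,\ A_3,\ A_4&1&E_8
\end{array}
\]
\item A threefold for which $S_0$ is a cone of degree $d\le3$ over an elliptic curve (three one-parameter families).
\item One of two threefolds for which $S_0$ is integral and not normal. Here $d=6$.
\item One of eight threefolds for which $S_0$ is reducible.
\end{enumerate}
\end{thm}

Combining Theorem \ref{main} with \cite{SZ24,EZ26} gives the following.

\begin{cor}\label{cor}
Every non-compact shrinker of complex dimension three is biholomorphic to a member of one of the $57$ K-polystable families. The two exceptional threefolds carry no shrinker.
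\end{cor}

\begin{rmk}\rm
We do not construct metrics. The statement that all $57$ families carry shrinkers is the existence part of the Sun-Zhang conjecture for these threefolds, and it is not proved here. For the toric case see \cite{Tor26}. The families in Theorem \ref{list}(3) have moduli and are not products. They are non-compact counterparts of the threefolds of family 2.28 studied in \cite{MW23,Wan24}.
\end{rmk}

Our starting point is Wang's criterion \cite{Wan24}. It tests the weighted K-polystability of a Fano variety with a torus action on a multi-graded linear series over a quotient. For a fibration over $\IA^1$ we use the general fiber $S$ in place of the quotient. The problem becomes the computation of a delta invariant of $S$ in which sections are weighted by the exponential of a filtration. A variance estimate, combined with the Abban-Zhuang method \cite{AZ22}, compares this with the unweighted invariant. That settles all but four of the cases where the torus has rank one. Those four are close to the boundary of stability and need separate arguments. For instance, the quintic with $2A_1$ is unstable because
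\[
20e^{1/2}-2e^{3/2}-24=0.011\ldots>0 .
\]

The classification uses the method of Mori and Mukai \cite{MM83}. The Du Val surfaces that occur are among those listed in \cite{CP21}. Non-normal sextic fibers in smooth threefolds were found by Fukuoka \cite{Fuk18}, and normal crossing fibers were studied in \cite{Log22}.

Section \ref{prelim} reduces stability to the general fiber and gives the two basic estimates. Section \ref{class} contains the classification. We decide stability for the actions of rank one in Section \ref{rankone}, and for the remaining threefolds in Section \ref{ranktwo}.

\section{Preliminaries}\label{prelim}

\subsection{Notation and conventions}
We work over $\IC$. Throughout, $X$ is a smooth threefold and $\pi:X\to Y$ is a polarized Fano fibration with $\dim Y>0$. We put $L=-K_X$. A torus $\IT$ acts effectively on $X$, and a \emph{Reeb vector} is an element $\xi$ of its real Lie algebra that gives $\CO(Y)$ a positive grading. A rational Reeb vector generates a \emph{good} $\IG_m$-action. The \emph{core} is the fiber over the vertex of $Y$. It is connected and meets every nonempty closed invariant subset. A \emph{line} is a compact integral curve of $L$-degree one.

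\subsection{Valuative criterion}
The weight spaces of $R_k=H^0(X,kL)$ are finite dimensional. Let $v$ be a $\IT$-invariant divisorial valuation on $X$. Choose a basis $\{s_i\}$ of $R_k$ that is compatible with $v$ and consists of eigenvectors, with weights $\chi_i$. Put
\[
W(\xi)=\lim_{k\to\infty} k^{-3}\sum_i e^{-\chi_i(\xi)/k},\qquad
S_\xi(v)=\lim_{k\to\infty}\frac{\sum_i v(s_i)e^{-\chi_i(\xi)/k}}{k\sum_i e^{-\chi_i(\xi)/k}},
\]
and $\beta(v)=A_X(v)-S_\xi(v)$. We use the following facts from \cite{SZ24,HMQWZ}.

The function $W$ has a unique critical point in the Reeb cone. This is the only Reeb vector whose Futaki invariant vanishes on product test configurations, and from now on $\xi$ denotes it. The pair $(X,\xi)$ is \emph{K-polystable} if every $\IT$-equivariant special test configuration that is not a product has positive Futaki invariant. As in \cite{Wan24}, we take $\IT$ maximal in this definition. It suffices to verify the condition for a subtorus containing $\xi$.

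Up to a positive factor, the Futaki invariant is minus the $e^{-\xi}$-weighted mean of the weights on the central fiber. This equals $\beta(v)$, where $v$ is the valuation defined by the central fiber. It does not change when $v$ is twisted by a cocharacter of $\IT$. If $X$ is toric, every invariant valuation is a twist of the trivial one, so $X$ is K-polystable.

\subsection{Reduction to the general fiber}\label{fiber}
Let $Y=\IA^1$, with homogeneous coordinate $t$. Put $S=\{t=1\}$ and $S_0=\{t=0\}$, and let $\mu\subset\IT$ be the stabilizer of $t$. Then $X\setminus S_0=(S\times\IT)/\mu$.

After a base change and a twist, a special test configuration acts trivially on $t$. It then restricts to a $\mu$-equivariant test configuration of $S$. The central fiber of the restriction is integral, being a general fiber of a Fano fibration. Hence \emph{it suffices to test the valuations $v$ that extend a $\mu$-invariant divisorial valuation $u$ on $S$}. For these, $A_X(v)=A_S(u)$.

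Suppose that $\IT$ has rank one. Then $\mu$ is generated by the monodromy $\sigma$. We normalize weights so that $t$ has weight $1$, and write $\eta$ for the $\xi$-weight of $t$. A section in $R_k$ of weight $e$ has \emph{level} $\alpha=1+e/k$. On $S_0$ the level is the normalized weight for the canonical linearization of $-K_{S_0}$. The level of a fixed point is that of a local generator of $L$.

Let $V_c$ be the graded linear series on $S$ spanned by the restrictions of homogeneous sections of level at most $c$. On any Okounkov body of $-K_S$ there is a convex function $\alpha$ whose sublevel sets are the bodies of the $V_c$ \cite{BC11}. Its distribution is the Duistermaat-Heckman measure of $S_0$. For a function $f$ on the body, let $\bar f$ and $\Var(f)$ be its mean and variance for Lebesgue measure, and put
\[
\la f\ra=\overline{fe^{-\eta\alpha}}\big/\,\overline{e^{-\eta\alpha}} .
\]
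Choose a basis of $\sigma$-eigenvectors of $H^0(S,-kK_S)$ compatible with both $u$ and the $V_c$. It lifts to a homogeneous $\IC[t]$-basis of $R_k$. Summing over the powers of $t$ shows that $W$ is proportional to $\eta^{-1}e^\eta\,\overline{e^{-\eta\alpha}}$. Thus $\eta$ is the unique solution of
\begin{equation}\label{eta}
\la\alpha\ra=1-1/\eta .
\end{equation}
The left side decreases with $\eta$, so $\eta\le\bar\eta:=1/(1-\bar\alpha)$ whenever $\bar\alpha<1$. The same basis gives $\beta(v)=A_S(u)-S_\eta(u)$, where
\begin{equation}\label{Seta}
S_\eta(u)=\frac{\int S(V_c;u)\vol(V_c)e^{-\eta c}\,dc}{\int\vol(V_c)e^{-\eta c}\,dc}.
\end{equation}
We denote this value of $\beta$ by $\beta(u)$.

\subsection{Two estimates}
Let $E$ be a smooth curve on $S$, or the exceptional curve of the blowup of a point. Let $q\in E$, and let $(x_1,x_2)$ be the coordinates on the Okounkov body of the flag $(E,q)$.

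\begin{lem}\label{AZ}
If $\la x_1\ra<A_S(E)$ and $\la x_2\ra<1$, then $\beta(u)>0$ for every $u$ whose center contains $q$.
\end{lem}
\begin{proof}
This is the argument of \cite{AZ22}, in the relative form of \cite[Section 3]{Wan24}. Take a basis type divisor of $V_c$ compatible with $u$ and $E$, and write its pullback as $bE+\Gamma$. Inversion of adjunction gives
\[
u(\Gamma)\le\ord_q(\Gamma|_E)\,\big(A_S(u)-A_S(E)u(E)\big).
\]
In the limit, $b$ and $\ord_q(\Gamma|_E)$ are at most the means of $x_1$ and $x_2$ on $\{\alpha\le c\}$. So (\ref{Seta}) gives
$S_\eta(u)\le\la x_1\ra u(E)+\la x_2\ra(A_S(u)-A_S(E)u(E))<A_S(u)$.
\end{proof}

A log-concave distribution on an interval of length $\tau$ has variance at most $\tau^2/12$. Indeed, its density crosses the truncated exponential density with the same mean twice, so it has the smaller variance. For truncated exponentials the bound is a direct computation.

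\begin{lem}\label{kappa}
Put $K(s)=\log\overline{e^{-s\alpha}}$ and $\kappa^2=e^{K(2\eta)-2K(\eta)}-1$. Then $\kappa$ increases with $\eta$. For every nonnegative concave function $f$ and every divisorial valuation $u$,
\[
\la f\ra\le\bar f+\kappa\sqrt{\Var(f)}\le\Big(1+\frac\kappa{\sqrt2}\Big)\bar f,
\qquad S_\eta(u)\le\Big(1+\frac\kappa{\sqrt2}\Big)S(-K_S;u).
\]
If $S_0$ is integral and the range of $\alpha$ has length $\tau$, then $1+\kappa^2\le e^{\eta^2\tau^2/12}$.
\end{lem}
\begin{proof}
Monotonicity follows from the convexity of $K$. The density defining $\la\cdot\ra$ has variance $\kappa^2$, so the first inequality is Cauchy-Schwarz. The second is Berwald's inequality $\overline{f^2}\le\frac32\bar f^{\,2}$ on a planar convex body. For $u$, apply Cauchy-Schwarz to the basis chosen above and Berwald's inequality to the concave transform of $u$. If $S_0$ is integral, the distribution of $\alpha$ is log-concave, so $K''\le\tau^2/12$.
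\end{proof}

\section{The classification}\label{class}

\subsection{Integral central fibers}
Let $Y=\IA^1$, fix a good action, and suppose that $S_0$ is irreducible. Then $S_0$ is reduced, because a del Pezzo fibration has a section. If $S_0$ is normal, it has Du Val singularities or is a cone over an elliptic curve \cite{HW81}. The \emph{sink} is the fixed component of highest level.

\begin{lem}\label{sink}
{\rm(1)} $S_0$ is smooth along the sink. If local coordinates there have weights $-a,-b\le0$, the sink has level $a+b$.

{\rm(2)} Suppose that the sink is a point, with homogeneous local coordinates $(t,x,y)$ on $X$. Then $x,y$ are local coordinates at a $\sigma$-fixed point $p\in S$. In degree $k$, the series $V_c$ is defined by $\nu\ge k(a+b-c)$, where $\nu$ is the monomial valuation at $p$ with weights $(a,b)$.

{\rm(3)} A Du Val point of $S_0$ with Coxeter number $h$ has level $-1/h$.
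\end{lem}
\begin{proof}
The repelling cell of the sink in $X$ is smooth and locally closed \cite{BB73}. It lies in $S_0$ and contains the general point of $S_0$. So it is open in $S_0$, which proves (1).

For (2), let $p$ be the point $t=1$ of the $t$-axis. A homogeneous section of level $a+b+e/k$ has an expansion $\sum c_{ij}t^{e+ai+bj}x^iy^j$. It is regular along $S_0$ exactly when $e+\nu\ge0$.

For (3), choose homogeneous coordinates in which $t$ is the standard ADE polynomial. The sum of their weights is $1+1/h$.
\end{proof}

Let $X_Q=\{xy+z^2+tw^2=0\}\subset\IP^3\times\IA^1$. Besides the action of $\mathrm{SO}_3$, it has for every $f\in\IC[t]$ the automorphisms
\begin{equation}\label{eichler}
(x,z)\mapsto(x-2fz-f^2y,\ z+fy),\qquad (x,w)\mapsto(x-2tfw-tf^2y,\ w+fy).
\end{equation}

In Table \ref{tab}, polygons are given by their vertices. The triangle $\D_0$ has vertices $(0,0),(2,0),(0,3)$, and $\D_1=\D_0\cap\{x+y\ge1\}$. In each row, the Duistermaat-Heckman measure of $S_0$ is the distribution on $\D$ of
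\[
\alpha=a(1-x)+b(1-y).
\]
A star means that $S_0$ is toric with moment polygon $\D$. The last two columns will be used in Section \ref{rankone}.

\begin{table}[ht]
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l|l|c|c|c}
d&S_0&\D&(a,b)&\bar\alpha&\kappa^2\text{ at }\bar\eta\\\hline
6&A_1\ (\text{three lines})&\D_0&(\frac12,\frac12)&\frac16&<0.13\\
6&A_2&\D_0&(\frac23,\frac13)&\frac29&<0.12\\
6&A_2+A_1\ {*}&\D_0&(\frac76,\frac56)&&\\
6&2A_1\ {*}&(0,0),(2,0),(1,2),(0,2)&(1,\frac12)&&\\
6&\text{fiber of }N_2&(0,0),(1,0),(0,6)&(\frac56,\frac16)&\frac7{18}&<0.11\\\hline
5&A_1&\D_1&(\frac12,\frac12)&\frac1{15}&<0.07\\
5&A_2&\D_1&(\frac23,\frac13)&\frac2{15}&<0.06\\
5&A_3&(0,0),(2,0),(\frac12,2),(0,2)&(\frac12,\frac14)&\frac15&<0.07\\
5&A_4&(0,0),(2,0),(0,\frac52)&(\frac35,\frac25)&\frac4{15}&<0.11\\
5&A_2+A_1\ {*}&\D_1&(\frac76,\frac56)&&\\
5&2A_1\ {*}&(0,0),(1,0),(2,1),(1,2),(0,1)&(\frac12,\frac12)&&
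\end{array}
\]
\caption{Actions of rank one in degrees five and six. The threefold $N_2$ is defined in Proposition \ref{nonnormal}.}\label{tab}
\end{table}

\begin{prop}\label{large}
If $S_0$ is smooth, then $X\cong S\times\IA^1$. Each of the thirteen singular Du Val del Pezzo surfaces of degree at least five is the central fiber of exactly one $X$. Three of these threefolds are $X_Q$ and its blowups along one or both of the sections $[1:0:0:0]$ and $[0:1:0:0]$. For the other ten, the good action is unique up to conjugation and is given in Table \ref{tab}.
\end{prop}
\begin{proof}
The family $X$ is determined by an equivariant formal arc in the base of the equivariant miniversal deformation of $S_0$ \cite{Rim80}. Every such arc algebraizes, since the anticanonical ring is graded and $t$ has positive weight. If $S_0$ is smooth, then it is rigid or the action on it is trivial. In both cases the arc is constant.

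Let $S_0$ be singular with $d\ge5$. It is determined by its singularities and its number of lines \cite[Chapter 8]{Dol12}, and $H^2(T_{S_0})=0$ \cite[Proposition 3.1]{HP10}. So its deformation space is the product of those of its singular points $P$. By Lemma \ref{sink}(3), the constant term $c_P$ in the versal unfolding of $P$ has weight $1$. All other parameters have weight less than $1$. Hence along the arc each $c_P$ is a multiple of $t$ and the other parameters vanish. The total space is smooth exactly when all these multiples are nonzero. Conversely, every action on $S_0$ whose singular points have levels $-1/h$ gives such an $X$.

Seven of the thirteen surfaces are toric. Three of the seven have one singular point. For them $X$ is the family $c_P=t$, whatever the action, and the stated threefolds realize them. The other four have two singular points. The two level conditions determine the action, and the torus rescales the two $c_P$ independently.

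The six non-toric surfaces have one singular point. They have at most one normalized action up to conjugation, so it remains to exhibit it. Start from one of the following toric surfaces, with the action given by the function $j$ on its polygon. Blow up $n$ general points of the fixed curve where $j$ is maximal, and take the anticanonical model.
\[
\begin{array}{c|cccc}
\text{surface}&\IP^2&\IP(1,1,2)&\text{sextic with }2A_1&\IP(1,2,3)\\\hline
j&x+y&2x+y&2x+y&3x+2y\\
n&3&2&1&1\\
\text{result}&d=6,\ A_1&d=6,\ A_2&d=5,\ A_3&d=5,\ A_4
\end{array}
\]
The density of $j$ drops by $n(j-j_{\max}+1)_+$, which gives the corresponding rows of Table \ref{tab}. Blowing up the sink in the first two results gives the quintics with $A_1$ and $A_2$.
\end{proof}

\begin{prop}\label{small}
Suppose that $S_0$ is normal and singular, and that $X$ is not in Proposition \ref{large}. Then either $d\le3$ and $X=\{F+tw^e=0\}$, where $F$ defines a smooth elliptic curve of degree $e=3,4,6$ in $\IP^2$, $\IP(1,1,2)$, $\IP(1,2,3)$ respectively, or $X$ is one of the following.
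\[
\begin{array}{c|l}
d=4&wv=q,\ xv=q'+tw^2,\text{ where }(q,q')\text{ is}\\
&(xy+xz,\,yz),\ (xy+z^2,\,yz),\ (x^2+z^2,\,y^2)\text{ or }(xy+z^2,\,y^2)\\
d=3&wv^2+c+tw^3=0,\text{ where }c\text{ is }x^3+y^3,\ vx^2+xy^2\text{ or }vx^2+y^3\\
d=2&y^2=v^3w+c+tw^4,\text{ where }c\text{ is }x^4\text{ or }vx^3\\
d=1&y^2=z^3+v^5w+tw^6
\end{array}
\]
The singularities appear in the order of Theorem \ref{list}. The range of $\alpha$ has length $\tau\le\frac45$ if $d=4$, and $\tau\le\frac12$ if $d\le3$.
\end{prop}
\begin{proof}
The Jacobian criterion shows that the listed threefolds are smooth. For the converse, lift homogeneous generators and relations of the anticanonical ring of $S_0$. Let $w$ and $v$ be generators of degree one of lowest and highest level. Write $|\cdot|$ for weights shifted so that $|w|=0$.

The vertex of an elliptic cone is a hypersurface singularity only if $d\le3$. In that case the action is the cone action, and the vertex is not the sink. Smoothness at the vertex forces the term $tw^e$. No other term containing $t$ has the same weight, and $\tau=1/e$.

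Now let $S_0$ be Du Val. By Lemma \ref{sink}, the singular points have negative level, so $\alpha_w<0$. For $d=3,4$ we use that hyperplane sections of the smooth surface $S$ are reduced.

\emph{Degree $1$.} The base point has level $\alpha_w+\alpha_v$, and the equation has weight $6(\alpha_w+\alpha_v)$. So the sink and the singular point are the coordinate points of $v$ and $w$. Smoothness of $S_0$ at the first and of $X$ at the second forces the terms $v^5w$ and $tw^6$. The weights allow no further terms.

\emph{Degree $2$.} The branch quartic has weight $2(\alpha_w+\alpha_x+\alpha_v)$. It contains a multiple of $v^3$, since the sink is smooth. So $2\alpha_x\ge\alpha_v-\alpha_w>0$. The singular point therefore lies over the coordinate point of $w$, and $tw^4$ occurs. If $v^3w$ did not occur, the quartic of $S_0$ would not involve $w$, and $S_0$ would not be Du Val. So $|v|=\frac13$. The quartic of $S$ has a term free of $w$. It is $x^4$ or $vx^3$, because $v^2x^2$ would make $S_0$ non-normal.

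\emph{Degree $3$.} Choose $x,y$ so that $x/v,y/v$ are local coordinates at a point of the sink. Their levels are nonnegative and have sum $\alpha_v$. Thus the singular point is the coordinate point of $w$, and the equation contains $wv^2$ and $tw^3$. So $|v|=\frac12<|x|+|y|$. The part $c$ free of $w$ is a reduced cubic of weight $1$. This forces $|x|,|y|<\frac12$. If $c$ does not involve $v$, it is a reduced binary cubic. Otherwise, up to order, it is $vx^2$ plus one of $xy^2$ and $y^3$.

\emph{Degree $4$.} Choose $y,z$ so that $y/v,z/v$ are local coordinates at a point of the sink. Then $|y|+|z|>|v|$. We may take the quadrics defining $S_0$ to be $Q=wv-q$ and $Q'=xv-q'$, with $q,q'$ free of $v$.

Suppose that the sink is a curve. If $|x|>0$, then along it $dQ$ is a linear form times $dw$. If $|x|=0$, then $dQ\wedge dQ'$ is a quadratic form times $dw\wedge dx$. Either form vanishes somewhere on the curve, contradicting Lemma \ref{sink}. So the sink is a point. Also $|x|<|v|$, since otherwise $Q'$ is reducible. Hence $q=q(x,y,z)$ and $q'=q'(y,z)$. If $|x|=0$, then $q$ and $q'$ are multiples of the same square, and $S_0$ lies on a reducible quadric. So $|x|>0$.

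In the chart $w=1$ the surface is $xq=q'$, which is singular at the origin. Thus $tw^2$ occurs in the second equation, and $|x|+|v|=1$. The conic $q$ is reduced, as one sees from the section $w=0$.

If $q'$ has rank two, take $q'=yz$. Then $|y|,|z|>|x|$. If $x^2$ occurred in $q$ it would be the only term, so it does not occur. Moreover $q$ is divisible by neither $y$ nor $z$, and does not contain both $y^2$ and $z^2$. This leaves $xy+xz$ and $xy+z^2$, up to order.

If $q'=y^2$, the singularity is isolated only if $q$ contains $z^2$ and one of $x^2,xz,xy$. This leaves $x^2+z^2$ and $xy+z^2$, after a change of coordinates. In the four cases $\tau=|v|$ equals $\frac34,\frac45,\frac23,\frac34$.
\end{proof}

\begin{prop}\label{nonnormal}
There are exactly two $X$ for which $S_0$ is integral and not normal. The first is $N_1=\Bl_{\{x=y=0\}}X_Q$. The second, $N_2$, has $d=6$ and the data in Table \ref{tab}. Its monodromy is a rotation of order six of the hexagon of lines.
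\end{prop}
\begin{proof}
If $d\le3$, then $X$ is a weighted hypersurface $\{F=0\}$. A singular curve of $S_0$ would meet $\{\partial_tF=0\}$ in a singular point of $X$. So $d\ge4$, and $S_0$ is not a cone, since its embedding dimension is at most three. By \cite{Rei94}, the conductor of the normalization maps two-to-one onto a line, and there are three cases.
\begin{enumerate}
\item[(i)] The normalization is the Veronese surface and the conductor is a conic.
\item[(ii)] It is the scroll $S(2,d-2)$ and the conductor is a conic directrix.
\item[(iii)] It is the scroll $S(1,d-1)$ and the conductor is the directrix plus a ruling.
\end{enumerate}
In (i) and (ii) there are two pinch points. In (iii) there is one point of type $z^2=y^2(x^2-4y)$. All other singular points are normal crossings. The Milnor fibers of these three types have Euler numbers $2$, $5$ and $0$. Integrating over $S_0$ gives $12-d=\chi(S)=1+4$, $2+4$ and $1+5$ in the three cases. So (i) is impossible, and $d=6$ in (ii) and (iii).

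In case (ii), $X$ has relative Picard number two and the double line spans an extremal ray. By \cite{Mor82}, its contraction is the blowup of a smooth non-compact curve $B$ in a Fano fibration $X'$. The central fiber of $X'$ has degree greater than six, so it is normal. It has Picard number one, and it is singular at the point of $B$, since otherwise $S_0$ would be normal. Hence $X'=X_Q$, and $B$ is an invariant bisection through the vertex. If $x,y,z$ have equal weights, then $B$ is a non-isotropic line in the chart $w=1$. Otherwise, up to symmetry, $B=\{y=0,\ x=cz^m\}$. Using $\mathrm{SO}_3$ or (\ref{eichler}), we move $B$ to $\{x=y=0\}$. Conversely, $-K_{N_1}$ is the restriction of the ample class $\CO(1,1)$ on $X_Q\times\IP^1$.

In case (iii), the action has equal weights on the two glued lines. The local equation shows that these weights are $\frac16$. The four vertices of the polygon of the scroll then have levels $0,\frac16,\frac16,1$, and $(a,b)=(\frac56,\frac16)$. This gives the row of Table \ref{tab}. Since $H^2(S_0)$ has rank one, so does $H^2(S)^\sigma$. Hence $\sigma$ is a rotation of order six, which is unique up to conjugacy and has one fixed point. The valuation $\nu$ of Lemma \ref{sink}(2) does not depend on the choice of $\sigma$-eigencoordinates there. As $(S,\sigma,\nu)$ determines $X$, uniqueness follows.

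For existence, use exponential eigencoordinates on the open torus of $S$. Then $H^0(-K_S)$ is spanned by $1$ and the six series $\sum_{j-i\equiv r\,(6)}x^iy^j/(i!\,j!)$. The space of $\nu$-initial forms is spanned by
\[
1,\ y,\ y^2,\ y^3,\ y^4,\ x+y^5/120,\ xy+y^6/720 .
\]
These define the projection of $S(1,5)$ described in (iii). Its homogeneous coordinate ring has the Hilbert function of $S$ \cite{Rei94}, so it is the whole associated graded ring. The $\mu_6$-invariants of the Rees algebra therefore give a family $X\to\IA^1$ with this central fiber.

At each of the two singular fixed points of $S_0$, the local equation has weight $1$. At the point of level zero all weights are positive, so $X$ has equation $z^2-y^2(x^2-4y)=ct$. Here $c\ne0$ because $S$ is smooth. Hence $X$ is smooth at a general point of the double line. At the other fixed point the coefficient of $t$ has weight zero. It is thus constant along the double line, and so nonzero. Therefore $X$ is smooth.
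\end{proof}

\subsection{The remaining cases}
Let $X=\Bl_BX'$ be an extremal contraction onto a smooth curve $B$. By \cite[Proposition 4.5]{MM83}, $X'$ is again a Fano fibration unless $B\cong\IP^1$ has normal bundle $\CO(-1)^{\oplus2}$. When $X'$ is a Fano fibration, we call it a \emph{blowdown} of $X$. Ampleness of $-K_X$ imposes two conditions on $B$.
\begin{enumerate}
\item[(B1)] $B$ meets no line other than itself. It meets every other smooth compact curve $C$ in a scheme of length less than $-K_{X'}\cdot C$.
\item[(B2)] If $B\cong\IP^1$, both summands of its normal bundle have degree at least $-1$.
\end{enumerate}
Call $X'$ \emph{saturated} if its core is covered by lines and every line meets another one. By (B1), a saturated $X'$ is not a blowdown.

Call a compact surface $D\subset X$ \emph{negative} if $D$ is a plane or a normal quadric and $-D|_D$ is ample.

\begin{lem}\label{mori}
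A surface $D$ in the core is a whole fiber over $\IA^1$, the exceptional divisor of a blowdown, or negative. Distinct negative surfaces are disjoint.
\end{lem}
\begin{proof}
The zero set of a nonconstant homogeneous function is connected and contains $D$. Unless it equals $D$, another component meets $D$, and so $D$ is not nef. Then $D$ is the exceptional divisor of an extremal contraction, and \cite{Mor82} gives the first claim. If two negative surfaces $D,D'$ met, then $D^2D'$ would be negative when computed on $D$ and nonnegative when computed on $D'$.
\end{proof}

\begin{prop}\label{reducible}
If $Y=\IA^1$ and $S_0$ is reducible, then $X$ is one of the following eight blowups along a curve in the central fiber.
\begin{itemize}
\item $\IP^2\times\IA^1$ along a line $(M_1)$ or a conic $(M_2)$.
\item $M_1$ along a ruling of its exceptional divisor $(M_3)$.
\item $\IP^1\times\IP^1\times\IA^1$ along a ruling $(M_4)$ or the diagonal $(M_5)$.
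\item $\IF_1\times\IA^1$ along the negative section $(M_6)$.
\item $X_Q$ along the conic $\{t=w=0\}$ $(M_7)$ or the ruling $\{t=x=z=0\}$ $(M_8)$.
\end{itemize}
The threefolds $M_1,M_3,M_4,M_6$ are toric.
\end{prop}
\begin{proof}
By Lemma \ref{mori}, a sequence of blowdowns with compact centers leads to some $X'$ with integral central fiber $S_0'$. Let $B\subset S_0'$ be the first center.

Suppose that $d\le7$. A positive combination of the $(-1)$-curves of $S$ is a multiple of $-K_S$. These curves sweep out an ample divisor $\Lambda$ on $X'$, and $\Lambda\cap S_0'$ is a connected union of lines. By (B1), this union is $B$. By (B2), the normal bundle of $B$ is $\CO\oplus\CO(-1)$. So the deformations of $B$ sweep out a smooth surface germ of degree $-1$ on $B$. This germ is the support of $\Lambda$, contradicting ampleness.

Thus $d\ge8$, and $X'$ is a product or $X_Q$. For a product, $-K_S-B$ must be ample. This gives $M_1,M_2,M_4,M_5,M_6$, and a section of $\IF_1$ of square one. The last choice gives $M_6$ again, by an elementary transformation. For $X_Q$, apply (B1) to the rulings of the cone. It shows that $B$ is a ruling or a smooth plane section. By $\mathrm{SO}_3$ and (\ref{eichler}), these give $M_8$ and $M_7$.

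In $M_1$, every compact curve in the core meets a ruling of the exceptional divisor. So the only further blowup is $M_3$. Restriction to the components of the core shows that all eight threefolds are Fano fibrations and that $M_2,\dots,M_8$ are saturated. The components are
\begin{gather*}
\IP^2\cup\IF_1,\quad \IP^2\cup\IF_4,\quad \IF_1\cup\IF_1\cup\IF_1,\quad \IF_0\cup\IF_0,\\
\IF_0\cup\IF_2,\quad \IF_1\cup\IF_1,\quad \IP(1,1,2)\cup\IF_2,\quad \IF_2\cup\IF_2,
\end{gather*}
so the eight are distinct.
\end{proof}

\begin{prop}\label{higher}
If $\dim Y=2$, then $X$ is one of
\begin{gather*}
\IP^1\times\IA^2,\qquad \Bl_p(\IP^1\times\IA^1)\times\IA^1,\qquad \IP^1\times\Bl_0\IA^2,\\
\text{the blowup of }\IP^1\times\Bl_0\IA^2\text{ along a line},\qquad
X_C=\{xz_0^2+yz_1^2+z_2^2=0\}\subset\IP^2\times\IA^2 .
\end{gather*}
If $\dim Y=3$, then $X$ is one of
\begin{gather*}
\IA^3,\quad \Bl_0\IA^2\times\IA^1,\quad \CO_{\IP^2}(-1),\quad \CO_{\IP^2}(-2),\quad \CO_{\IP^1\times\IP^1}(-1,-1),\\
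\text{the blowups of }\CO_{\IP^2}(-1)\text{ along a fiber and along a linear }\IP^1\subset\IP^2,\\
X_A=\Bl_0\{xy+z^2+w^3=0\}.
\end{gather*}
All are toric except $X_C$ and $X_A$.
\end{prop}
\begin{proof}
Suppose first that $X$ has no blowdown and that the core contains a surface $D$. Then $D$ is negative. An extremal ray positive on $D$ cannot be divisorial, by Lemma \ref{mori}. It cannot be of fiber type, since $D$ would dominate a non-compact base. So $-D$ is nef and the core is $D$. By \cite{Mor82}, $X$ is one of the three line bundles or $X_A$. Here we use that a positively graded ring is determined by its completion.

Suppose next that $X$ has no blowdown and that the core contains no surface. Then $X=Y=\IA^3$, or $X$ is a conic bundle over $Y=\IA^2$. In the second case, split off the nondegenerate part of the graded quadratic form. A central conic of rank three or two gives the first two threefolds of the list. In rank one, smoothness puts the form in the shape $xz_0^2+\varphi z_0z_1+yz_1^2+z_2^2$ with $\varphi\in(x,y)^2$. By homogeneity, $\varphi$ is a multiple of a power of $x$ or of $y$. Completing the square gives $X_C$.

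It remains to blow up invariant curves. A smooth invariant curve in a graded affine space is an axis in suitable coordinates. So $\IA^3$ gives $\Bl_0\IA^2\times\IA^1$. There (B1) allows only the core, whose blowup is that of $\CO_{\IP^2}(-1)$ along a fiber. In $\CO_{\IP^2}(-1)$, it allows a linear $\IP^1$ or the strict transform of an axis. In $\IP^1\times\IA^2$, it allows the core or a section over an axis. In $\IP^1\times\Bl_0\IA^2$, it allows only a line. The core of $X_C$ is a line with normal bundle $\CO(1)\oplus\CO(-2)$, which (B2) excludes. All other threefolds in the list are saturated. In each case $-K_X$ is ample on the components of the core.
\end{proof}

\section{K-polystability for actions of rank one}\label{rankone}

\subsection{Degree at most four}
\begin{prop}\label{low}
Every $X\to\IA^1$ with $d\le4$ is K-polystable.
\end{prop}
\begin{proof}
We have $\delta(S)\ge\frac43$ by \cite[Section 2]{ACC+}. By Lemma \ref{kappa}, it suffices to show that $\kappa^2<\frac29$. For a product, $\kappa=0$. Otherwise we use Proposition \ref{small} and the bound $\bar\alpha\le\min\alpha+\frac23\tau$, valid for a convex function on a planar body.

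If $d\le3$, then $\min\alpha\le0$ and $\tau\le\frac12$, so $\eta\le\frac32$. If $d=4$, then $\min\alpha\le-\frac18$ and $\tau\le\frac45$, so $\eta\le\frac{120}{71}$. In both cases $\eta\tau<\frac32$. Hence $\kappa^2<e^{3/16}-1<\frac29$.
\end{proof}

\subsection{Degrees five and six}
We need the following unweighted data. In the first two rows, $E$ is a line through the point. In the others, $E$ is the exceptional curve of its blowup. The density of $x_1$ is proportional to the listed function, on the interval in $[0,\infty)$ where that function is nonnegative.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|l|c|c|c}
d&\text{point of }S&\text{density of }x_1&\bar x_1&\Var(x_1)&\bar x_2\\\hline
5&\text{on one line}&\min(1+x_1,4-2x_1)&\frac{13}{15}&\frac{97}{450}&\frac{11}{15}\\
5&\text{on two lines}&\min(1+x_1,4-2x_1)&\frac{13}{15}&\frac{97}{450}&\frac{13}{15}\\
5&\text{on no line}&\min(x_1,10-4x_1)&\frac32&&\le\frac7{10}\\
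6&\text{on no line}&\min(x_1,6-2x_1)&\frac53&\frac7{18}&\frac23\text{ or }\frac79\\
6&\text{on two lines}&\min(x_1,1,4-x_1)&2&&\frac49
\end{array}
\]
These come from the Zariski decomposition of $-K_S-x_1E$, compare \cite[Section 2]{ACC+}. In the first two rows, the negative part is $(x_1-1)_+$ times the sum of the three lines meeting $E$. In the next two, it is $(x_1-2)_+$ times the sum of the five, respectively three, conics through the point. The last row is toric, and there $q$ is taken off the strict transforms of the two lines.

In the second row, $x_2$ has the same distribution as $x_1$. In the fourth, $\bar x_2=\frac79$ exactly when $q$ is the direction of a conic, and then $x_2$ has density $\frac13\min(2,4-2x_2)$ on $[0,2]$.

By the Picard-Lefschetz formula, $\sigma$ acts on $H^2(S)$ as a Coxeter element of the root system of $S_0$ when $S_0$ is Du Val.

\begin{prop}\label{easy}
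The seven threefolds without a star in Table \ref{tab} are K-polystable. So is the product of the quintic del Pezzo surface and $\IA^1$.
\end{prop}
\begin{proof}
Since $\kappa$ increases with $\eta$, it is bounded by its value at $\bar\eta$. This value involves only integrals of exponentials of linear functions over $\D$, and is bounded in Table \ref{tab}. We apply Lemmas \ref{AZ} and \ref{kappa}.

Let $d=5$. Centers not contained in a line have $\beta>0$ if $\kappa^2<\frac29$. All centers have $\beta>0$ if $\kappa^2<(\frac2{15})^2/\frac{97}{450}=\frac8{97}$. The latter bound holds for the product and for $A_1,A_2,A_3$. For $A_4$, the monodromy has order five. It preserves no line and no point on a line, so the former bound suffices.

Let $d=6$. Then $\sigma$ rotates the hexagon of lines with order $2$, $3$ or $6$, so no invariant center lies in the hexagon. By the fourth row, it suffices that $\kappa^2<\min(\frac27,\frac8{49})$. This holds in all three cases.
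\end{proof}

For three of the starred rows we locate $\eta$ more precisely. Put $\Phi(\eta)=\la\alpha\ra-1+1/\eta$. All the integrals are elementary. For example,
\[
\int_{\D_0}e^{\lambda x+\lambda'y}=\frac1{\lambda\lambda'}+\frac1{3\lambda'-2\lambda}\Big(\frac{2e^{3\lambda'}}{\lambda'}-\frac{3e^{2\lambda}}{\lambda}\Big).
\]
Evaluating them gives the following values, to within $0.001$.
\[
\begin{array}{l|c|c|c|l}
&\eta_1&\Phi(\eta_1)&\Phi(\eta_1+0.01)&\text{means at }\eta_1\\\hline
d=6,\ A_2+A_1&1.10&0.009&-0.002&\la x+y\ra=1.974\\
d=6,\ 2A_1&1.06&0.003&-0.008&\la x\ra=0.964,\ \la y\ra=0.953\\
d=5,\ A_2+A_1&1.04&0.005&-0.005&\la x+y\ra=2.034
\end{array}
\]
So $\eta_1<\eta<\eta_1+0.01$. The $\eta$-derivative of each listed mean is a covariance of two log-concave variables with ranges at most $3$, so its absolute value is at most $\frac34$. Hence the true means are within $0.01$ of those listed.

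\begin{prop}\label{sextic1}
The sextic fibration with $A_2+A_1$ is K-polystable.
\end{prop}
\begin{proof}
Evaluation at $\eta=1.11$ gives $\kappa^2<0.3$, so $\frac23(1+\kappa/\sqrt2)<1$. The monodromy is a rotation of order six. It preserves no line and no conic, and its only fixed point is the point $p$ of Lemma \ref{sink}. It permutes the three conic directions at $p$ cyclically.

The order of a section along the $t$-axis is at most the order at the sink of its restriction to $S_0$. So $S_\eta(\ord_p)\le\la x+y\ra<2$. Lemma \ref{AZ} now handles all invariant valuations centered at $p$. For an invariant curve $Z$, use the flag given by its tangent direction at a general point. There $\ord_Z(E)=0$, so the proof of Lemma \ref{AZ} gives $S_\eta(Z)\le\la x_2\ra<1$.
\end{proof}

\begin{prop}\label{sextic2}
The sextic fibration with $2A_1$ is K-polystable.
\end{prop}
\begin{proof}
Evaluation at $\eta=1.07$ gives $\kappa<0.48$. It also shows that the density $g=e^{-\eta\alpha}/\overline{e^{-\eta\alpha}}$ is less than $2.1$ at the lowest level $\alpha=-\frac12$.

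The toric curve $\{x=0\}$ is a conic of square zero in the smooth locus of $S_0$. Its equation lifts to a homogeneous section on $X$. So in Lemma \ref{sink}(2) we may assume that $x=0$ defines a smooth conic $C\subset S$. No line of $S_0$ contains the sink, so $p$ lies on no line.

Identify the open torus of $S$ with $(\IC^*)^2$ so that $p=(1,1)$ and $C=\{z_1=z_2\}$. Since $\sigma(x,y)=(x,-y)$, we have $\sigma(z_1,z_2)=(z_2^{-1},z_1^{-1})$. Its fixed curve $\Gamma=\{z_1z_2=1\}$ is given near $p$ by $y=0$. It has degree $4$ and square $2$, and passes through two opposite vertices $q_0,q_\infty$ of the hexagon. These are the only invariant centers in the hexagon.

The Okounkov body of the flag $(C,p)$ is the polygon $\D$ of Table \ref{tab}. By Lemma \ref{sink}(2), $\alpha\ge\frac32-x-\frac y2$ on it. Both sides have the same mean, so they are equal. In particular, after normalizing by the degree, sections of $V_c$ satisfy
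\begin{equation}\label{ordC}
\ord_C\ge\tfrac12-c .
\end{equation}

\emph{Centers in $C$.} At $p$, Lemma \ref{AZ} applies because $\la x\ra,\la y\ra<1$. Let $q\ne p$ be a point of $C$ in the open torus. On the graded piece of order $x$ along $C$, we have $\ord_p+\ord_q\le m(x):=\min(2,4-2x)$. Using bases compatible with both points, we get $\la x_2\ra\le\la m\ra-\la y\ra$ for the flag $(C,q)$. Since $g$ increases with $y$, we have $\la m\ra\le2\la y\ra$. So $\la x_2\ra<1$, and Lemma \ref{AZ} applies.

\emph{Other centers meeting the open torus.} Blow up a general point of the center. Then $\la x_1\ra\le\frac53+0.48\sqrt{7/18}<2$. In a direction that is not that of a conic, $\la x_2\ra<1$ by Lemma \ref{kappa}. The involution $\sigma$ exchanges the two conic pencils other than $|C|$. So only the direction of a conic $C'\in|C|$ remains.

Replacing a factor $C^j$ of a section by $C'^j$ raises $x_2$ by $j$, and $x_2\le2$ on the whole body. With (\ref{ordC}), this gives $\alpha\ge x_2-\frac32$. Hence $g\le2.1\,e^{1-x_2}$ where $x_2\ge1$. The function $\min(x_2,1)$ has mean $\frac23$ and variance $\frac19$. Therefore
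\[
\la x_2\ra\le\frac23+\frac{0.48}3+2.1\cdot\frac23\int_0^1s(1-s)e^{-s}\,ds<0.98 .
\]

\emph{The two vertices.} Write a normalized divisor of $V_c$ as $j\Gamma+D$ with $\Gamma\not\subset D$. Then $D\cdot\Gamma=4-2j$, so $j\le2$. Also $\ord_p(D|_\Gamma)\ge\frac32-c-\frac j2\ge\frac12-c$. It follows that
\[
\ord_{q_0}+\ord_{q_\infty}\le4-(\tfrac12-c)_+\quad\text{on }V_c .
\]
Inversion in the torus preserves $C$ and $\Gamma$, hence every $V_c$, and it exchanges $q_0$ and $q_\infty$. So $S_\eta(\ord_{q_0})=S_\eta(\ord_{q_\infty})<2$. The two lines at each vertex are exchanged by $\sigma$. Thus an invariant center on the exceptional curve contains a point with $\bar x_2=\frac49$, and Lemma \ref{AZ} applies.
\end{proof}

\begin{prop}\label{unstable}
The quintic fibrations with $2A_1$ and $A_2+A_1$ are K-unstable for every polarization.
\end{prop}
\begin{proof}
Since $\Aut(S)$ is finite, the torus has rank one. A Reeb vector that violates (\ref{eta}) is destabilized by a product test configuration. So assume (\ref{eta}).

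We claim that $\la x+y\ra>2$. For $A_2+A_1$ this was computed above. For $2A_1$, the function $s=x+y$ has density proportional to $\min(s,1)$ on $[0,3]$, and $\alpha=1-s/2$. We have
\[
\int_0^3(s-2)\min(s,1)\,e^{s/2}\,ds=20e^{1/2}-2e^{3/2}-24>0 .
\]
So $\Phi(1)<0$. Hence $\eta<1$ and $\la\alpha\ra=1-1/\eta<0$, which proves the claim.

Consider the one-parameter subgroup of the torus of $S_0$ with weight function $\ell=x+y-2$. It acts on the smoothing parameter $c_P$ with weight $-h\ell(P)$. This is $-2$ at each $A_1$ point and $0$ at the $A_2$ point. Define a family over $\IA^1_t\times\IA^1_\epsilon$ by $c_P=\epsilon^2t$ at the $A_1$ points and $c_P=t$ at the $A_2$ point. It is an equivariant test configuration of $X$ in which $\epsilon$ has weight $-1$. Its central fiber has only curves of $A_1$ singularities, so it is special. Its Futaki invariant is a positive multiple of $-\la\ell\ra<0$.
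\end{proof}

\section{K-polystability for actions of higher rank}\label{ranktwo}

Apart from toric threefolds, ten cases remain. Each has an action of a torus $\IT$ of rank two. If $\IT$ is not maximal then $X$ is toric, so we may assume that it is. The invariant rational functions form the function field of $\IP^1$. Up to twist and scaling, a non-toric invariant divisorial valuation is $\ord_D$, where $D$ is any invariant prime divisor over the corresponding point of $\IP^1$. So we need one inequality for each point, as in \cite{IS17,Wan24}.

\begin{prop}\label{quadric}
The threefold $X_Q$, its two blowups in Proposition \ref{large}, and $N_1$ are K-polystable.
\end{prop}
\begin{proof}
Here $\mu=\IG_m\times\mu_2$, and the second factor acts by a sign on the invariant function $z/w$ of the first. By Section \ref{fiber}, only the divisors $D_z=\{z=0\}$ and $D_w=\{w=0\}$ need to be tested. They are linearly equivalent. Multiplication by $(w/z)^i$ maps the sections divisible by $z^i$ onto those divisible by $w^i$, and lowers the $\xi$-weight. Hence $S_\xi(D_z)\le S_\xi(D_w)$, and it suffices to show that $S_\xi(D_w)<1$.

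On $N_1$, the conics of the pencil $x/y$ on $S$ have degree two against both $L$ and $D_w$. So the normalized order along $D_w$ is at most $1$, and $S_\xi(D_w)<1$.

In the other three cases, $S_0$ has moment polygon $\{0\le j\le2-|r|,\ r\in I\}$, where $I$ is $[-2,2]$, $[-2,1]$ or $[-1,1]$. Here $j$ is the order along $D_w$, and $\alpha=(1-j)/2$. The weight is $e^{\eta j/2+\zeta r}$, and the critical point equations are $\la r\ra=0$ and $\la j\ra=2/\eta-1$. The first forces $\zeta\ge0$.

Suppose that $\la j\ra\ge1$, so that $\eta\le1$. Put $m=2-|r|$ and $\psi(m)=e^{\eta m/2}-1$. Then $r$ has density proportional to $\psi(m)e^{\zeta r}$. Since $\psi(m)/m$ increases, $r>0$ has probability at least $\frac37$. Since $\psi(2-r)/(1-r)$ increases on $[0,1)$, the mean of $r$ conditional on $r>0$ exceeds $\frac13$. Hence $\la|r|\ra=2\la r_+\ra>\frac27$, that is, $\la m\ra<\frac{12}7$. By the variance bound for log-concave distributions, the mean of $j$ at fixed $r$ is at most $\frac m2+\frac{m^2}{24}\le\frac7{12}m$. So $\la j\ra<1$, a contradiction.
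\end{proof}

\begin{prop}\label{sl2}
The threefolds $M_2$, $M_5$, $M_7$ and $X_A$ are K-polystable.
\end{prop}
\begin{proof}
Each has an action of $\mathrm{PGL}_2\times\IG_m$, and by symmetry $\xi$ lies in the second factor. The quotient of an open subset by $\IG_m$ is $Z=\IP^2$ with an invariant conic $B$, or, for $M_5$, it is $Z=\IP^1\times\IP^1$ with the diagonal $B$. The normalized piece of order $j$ is a complete linear series on $Z$ plus a fixed part $c(j)B$, and all these classes are proportional. We average over $j$ with density proportional to $e^{-\eta j}$ times the volume of the moving part.

The critical point equation says that the mean class is $-K_Z$. As in \cite[Section 5.1]{Wan24}, $\beta$ therefore equals the Fujita-Li invariant of $(Z,cB)$ with $c=\la c(j)\ra>0$. The pair $(\IP^2,cB)$ is K-polystable for $c<\frac34$ \cite{LS14}. By passing to the double cover, $(\IP^1\times\IP^1,cB)$ is K-polystable for $c<\frac12$. Their product test configurations come from $\mathrm{PGL}_2$, and so lift to $X$. It remains to bound $c$.

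For $M_2$ and $M_5$, let $j\ge0$ be the order in $t$. Then $c(j)=(1-j)_+$ and $\la j\ra=1$. A log-concave distribution on $[0,\infty)$ with mean $1$ has variance at most $1$. So $c=\frac12\la|j-1|\ra<\frac12$.

For $X_A$ and $M_7$, the open subset is the chart $\IA^3$ at the vertex of the quadric cone in the core, and $j$ is the degree of a polynomial. Thus $\la j\ra=3$. If $f(j)=j-2c(j)$ is the degree of the moving part, we need $\la f\ra>\frac32$. Let $q$ be the equation of $B$. The sections of $kL$ are spanned by the products $q^iP$ with $\deg P\le k+i$. For $M_7$ one also requires $\deg P\le2k$. So
\[
f=\min\Big(j,\frac{j+2}3\Big)\ \text{ for }X_A,\qquad f=\min\Big(j,\frac{j+2}3,2\Big)\ \text{ for }M_7 .
\]
The density is proportional to $f^2e^{-\eta j}$, so $\la j\ra$ and $\la f\ra$ decrease with $\eta$.

For $X_A$, the ratio $f/j$ is nonincreasing, so $3=\la j\ra\le3/\eta$. Comparing with $\eta=1$ gives
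\[
\la(1-j)_+\ra\le\frac{\int_0^1(1-j)j^2\,dj}{\int_1^\infty e^{-j}\,dj}=\frac e{12}<\frac14 .
\]
Hence $\la f\ra=\frac53-\frac23\la(1-j)_+\ra>\frac32$.

For $M_7$, integration at $\eta=0.64$ gives $\la j\ra=2.96\ldots$ and $\la f\ra=1.510\ldots$. So the true $\eta$ is less than $0.64$, and $\la f\ra>\frac32$.
\end{proof}

\begin{prop}\label{trinomial}
The threefolds $X_C$ and $M_8$ are K-polystable.
\end{prop}
\begin{proof}
Their anticanonical rings are Veronese subrings of the rings defined by the trinomials
\[
xz_0^2+yz_1^2+z_2^2\qquad\text{and}\qquad x'y+ez'^2+t'w^2 .
\]
In the second, $e$ is the equation of the exceptional divisor and $(x,z,t)=(ex',ez',et')$. Write the three monomials as $P_i=\prod_jT_{ij}^{l_{ij}}$. Each weight space is a monomial divisible by no $P_i$, times the space of all forms of some degree in $P_1,P_2$. Let $f_{ij}\ge0$ be the weighted mean of the normalized exponent of $T_{ij}$ in this monomial. Let $\lambda>0$ be the weighted mean of the normalized degree.

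The critical point equation says that the mean multidegree is that of $\prod T_{ij}/P_1$. Equivalently,
\[
f_{ij}=1-l_{ij}\gamma_i\quad\text{for some }\gamma_i\text{ with}\quad\gamma_1+\gamma_2+\gamma_3=1+\lambda .
\]
The divisor $\{T_{ij}=0\}$ has $\beta=l_{ij}(\gamma_i-\lambda/2)$. Every other fiber over $\IP^1$ has $\beta=1-\lambda/2$. Since $f_{ij}\ge0$, we have $\gamma_i\le\frac12$ whenever $P_i$ contains a square.

For $X_C$, all $\gamma_i\le\frac12$. So $\gamma_i\ge\lambda$ and $\lambda\le\frac12$, and all values of $\beta$ are positive.

For $M_8$, the involution $x'\leftrightarrow y$, $z'\leftrightarrow w$, $e\leftrightarrow t'$ preserves the anticanonical ring. It fixes $\xi$, by uniqueness of the critical point. So $\gamma_2=\gamma_3\le\frac12$, and $\gamma_1\ge\lambda$. Moreover, $2(1-\gamma_1)$ is the mean of $|\deg_{x'}-\deg_y|$, which is positive. Hence $\lambda<1$ and $\gamma_2-\lambda/2=(1-\gamma_1)/2>0$. Again all values of $\beta$ are positive.
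\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Section \ref{class} gives $10+23+3+2+8=46$ families with $\dim Y=1$, and $5+8$ others. The toric ones, which include the products with $d\ge6$, are K-polystable. Propositions \ref{low}--\ref{unstable} and \ref{quadric}--\ref{trinomial} decide all the rest.

A shrinker is a K-polystable polarized Fano fibration by \cite{SZ24,EZ26}, so it lies in one of the $57$ families. The map $\pi$ is the Remmert reduction of $X$. Its singular fiber is therefore determined by the complex structure, and it distinguishes the two exceptional threefolds from all others in the list.
\end{proof}

\end{document}
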